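\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\HFKa}{\widehat{HFK}}

\title[On symplectic geometry and the Berge conjecture]{On symplectic geometry and the Berge conjecture: knots with lens space surgeries bound rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Greene determined the lens spaces which arise by surgery on knots in the three-sphere by attaching to each such surgery a definite four-manifold and a changemaker vector in its homology. We show that these algebraic data always come from geometry. For every knot with an integral lens space surgery, the four-manifold is diffeomorphic to a connected sum of projective planes, and the knot bounds a symplectic disc whose singularities are ordinary multiple points, with the entries of the changemaker vector as multiplicities. In particular the knot is obtained from a ribbon knot by the corresponding full twists, and its slicing number equals its genus. The same holds for surgeries to small Seifert fibered L-spaces which bound negative definite plumbings. As another application we prove a sharp genus bound for these surgeries, and show that a knot attaining it is algebraic. The Berge conjecture itself remains open.
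\end{abstract}

\maketitle

\section{Introduction}

What must a knot look like if surgery on it produces a lens space? The expected answer is Berge's list \cite{Berge}. Floer homology confirms the list as far as Floer homology can see, but it has been hard to turn this into statements about the knot itself. In this paper we obtain some, for all knots with integral lens space surgeries. The starting point is the theorem of Hedden \cite{Hedden} and Rasmussen \cite{Ras} that the dual knot has simple Floer homology. We use it to build a symplectic four-manifold, and then read off the topology of the knot from holomorphic spheres.

\subsection{Background on the Berge Conjecture}

A knot on a genus two Heegaard surface of $S^3$ is \emph{doubly primitive} if it represents a member of a basis for the fundamental group of each handlebody. Berge observed that surgery along the surface slope is then a lens space.

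\medskip
\noindent{\bf Berge Conjecture:} {\em Every knot in $S^3$ with an integral lens space surgery is doubly primitive.}
\medskip

For a hyperbolic knot of genus $g$ with lens space slope $p$, the conjecture is known when $p\ge 4g-1$ by Baker \cite{Baker}, in tunnel number one by Li, Moriah and Pinsky \cite{LMP}, and when $g\le5$ by Schmalian and Sivek \cite{SS}. The strongest theorem which applies to all knots is Greene's \cite{GreeneLens}: the lens space, the homology class of the dual knot and the knot Floer homology all agree with those of one of Berge's examples.

We recall Greene's construction. Suppose that $S^3_p(K)$ is a lens space with $p>0$, and let $P$ be the negative definite linear plumbing which it bounds. Put $n=b_2(P)$, and let $W_p(K)$ be the trace of the surgery. By Donaldson's theorem, the closed manifold
$$P\cup -W_p(K)$$
has the intersection form of $\#_{n+1}\CPb$. In a suitable orthonormal basis, a generator of $H_2(W_p(K))$ has coordinates
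$$\sigma=(\sigma_0,\dots,\sigma_n),\qquad \sigma_i\ge0,\qquad \sum\sigma_i^2=p.$$
This is the \emph{changemaker vector} of the surgery. Greene's work concerns the lattice $\sigma^\perp$. It does not identify the smooth four-manifold, nor does it say what $\sigma$ means in a picture of $K$. For Berge's own knots there are descriptions by plane curves and blow-ups; see Yamada \cite{Yamada}.

\subsection{Statement of results - The role of symplectic geometry}

Our arguments apply to a larger class of manifolds than lens spaces.

\begin{defn}
Let $P$ be a negative definite plumbing of spheres $v_1,\dots,v_n$ with $v_i^2=-b_i\le-2$. We call $P$ \emph{admissible} if its graph is a chain or a star with three legs, and $\partial P$ is an L-space.
\end{defn}

Every lens space, with either orientation, bounds an admissible plumbing. So does every link of a quotient surface singularity. The vector $\sigma$ is defined for any admissible $P$ exactly as above.

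\begin{theorem}\label{thm:main}
Let $K\subset S^3$ be a knot and $p$ a positive integer. Suppose that $S^3_p(K)$ is a lens space or, more generally, the oriented boundary of an admissible plumbing $P$. Then
\begin{enumerate}
\item $P\cup -W_p(K)$ is diffeomorphic to $\#_{n+1}\CPb$.
\item $K$ bounds an immersed symplectic disc in the four-ball which is embedded except for one ordinary $\sigma_i$-fold point for each $\sigma_i\ge2$.
\item For some $N$, the knot $K$ is the closure of an $N$-strand braid
$$\prod_{i=0}^{n} a_i\,\tau_{\sigma_i}\,a_i^{-1}\ \prod_{j=1}^{N-1} c_j\,\eta\, c_j^{-1},\qquad a_i,c_j\in B_N,$$
where $\tau_k$ is the positive full twist on the first $k$ strands and $\eta$ is the positive half twist on the first two.
\end{enumerate}
\end{theorem}

An ordinary $k$-fold point is a singularity modelled on $k$ distinct complex lines through the origin of $\C^2$. Thus the lattice $\sigma^\perp$ always arises by blowing up the singular points of a rational curve with boundary $K$ and deleting its proper transform. This is the picture found by de Jong and van Straten \cite{dJvS} for Milnor fibers of sandwiched singularities, where the boundary of the curve is an algebraic link. Here nothing is assumed about the knot.

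The theorem has a purely three-dimensional consequence. The \emph{slicing number} of a knot is the least number of crossing changes which make it slice. Its \emph{four-dimensional clasp number} is the least number of double points of a generically immersed disc which it bounds in $B^4$.

\begin{cor}\label{cor:twist}
Let $K$ be as in Theorem \ref{thm:main}. There is a ribbon knot $K_*$, and there are disjoint discs $D_0,\dots,D_n$ in $S^3$ with $D_i$ meeting $K_*$ coherently in $\sigma_i$ points, such that $K$ results from one positive full twist along each $D_i$. The slicing number and the four-dimensional clasp number of $K$ both equal $g(K)$.
\end{cor}

When the spheres of the plumbing can be made symplectic, the method identifies the knot. Whether this happens is detected by the genus. Orient the $v_i$ so that adjacent spheres intersect positively, and let $\kappa\in H^2(P)$ be the canonical class, $\kappa(v_i)=b_i-2$. It has a square $\kappa^2\in\Q$. A knot is \emph{algebraic} if it is the link of an irreducible germ of a complex plane curve. Such a knot is an iterated torus knot.

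\begin{theorem}\label{thm:genus}
Suppose that $S^3_p(K)=\partial P$, with $p$ a positive integer and $P$ admissible. Then $p\ge 2g(K)$ and
$$\bigl(p-2g(K)\bigr)^2\ \ge\ p\,(n+1+\kappa^2).$$
If equality holds, then $K$ is an algebraic knot.
\end{theorem}

\begin{cor}\label{cor:torus}
Let $T_{a,b}$ be a positive torus knot and $p>ab$ an integer. If $S^3_p(K)\cong S^3_p(T_{a,b})$ as oriented manifolds, then $g(K)\le g(T_{a,b})$. If the genera are equal then $K$ is algebraic, and in particular it is not hyperbolic.
\end{cor}

For $p\ge ab+2$ the manifolds in this corollary have three singular fibers, so they are outside the reach of arguments with Heegaard tori.

These results fall short of the Berge conjecture. Theorem \ref{thm:main} gives no control of $N$ or of the conjugating braids, and Theorem \ref{thm:genus} identifies no hyperbolic knot.

\medskip
\noindent{\bf Outline:} Section \ref{sec:main} proves Theorem \ref{thm:main} and Corollary \ref{cor:twist}. Section \ref{sec:genus} repeats the construction with a different filling to prove Theorem \ref{thm:genus} and Corollary \ref{cor:torus}. Section \ref{sec:rest} shows on an example where the method stops.

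\section{Proof of Main Theorem}\label{sec:main}

\subsection{Outline}

Write $Y=S^3_p(K)$, let $K'\subset Y$ be the core of the surgery torus, and put $g=g(K)$. The knot $K'$ is the binding of a rational open book. Since $K'$ has simple Floer homology, the associated contact structure is tight, and so it is filled by a Stein structure on $P$. Because $p$ is positive, the contact planes near $K'$ turn far enough to become tangent to the meridian of $K$. This lets us undo the surgery by a symplectic cut. The result is a symplectic filling of $S^3$ in which $K$ bounds an embedded symplectic disc. Such a filling is a blown-up ball. Blowing down produces the singular disc, and a pencil of holomorphic spheres produces the braid.

The cut is a toric form of Gay's symplectic two-handle along a transverse knot \cite{Gay}. The last step follows Boileau and Orevkov \cite{BO}, who treat embedded surfaces.

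\subsection{The contact structure of the dual knot}

Since $Y$ is an L-space, $K$ is fibered \cite{Lens,GhFib,Ni} and $g=\tau(K)=g_4(K)$ \cite{Lens,FourBall}. Greene \cite[Theorem 1.1]{GreeneCable} shows that if the L-space $S^3_p(K)$ bounds a smooth negative definite four-manifold with torsion-free first homology, then $2g\le p-\sqrt p$. In particular
\begin{equation}\label{eq:large} p\ge 2g.\end{equation}

Let $M$ be the exterior of $K$, with meridian $\mu$ and longitude $\lambda$. Let $\pi:M\to\R/2\pi\Z$ be the fibration, of degree one on $\mu$. On the surgery torus $U=D^2\times S^1$ use positively oriented coordinates $(r,\phi,\theta)$, with $r\le1$, and extend them a little into $M$. We take the $\phi$-circles to represent $p\mu+\lambda$ and the $\theta$-circles to represent $\pm\mu$. The pair formed by these two classes has the same orientation as $(\mu,\lambda)$, so the $\theta$-circles represent $-\mu$. We may therefore assume that
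\begin{equation}\label{eq:pi} \pi=p\phi-\theta\end{equation}
near $\partial M$, and use this formula to extend $\pi$ over $Y-K'$.

We now carry out the Thurston--Winkelnkemper construction, in the form given for rational open books in \cite{BEV}. Choose a one-form $\beta$ on $M$ with $d\pi\wedge d\beta>0$ and with $\beta=(2-r)\,d\theta$ near $\partial M$. For large $C$ the form $\alpha=\beta+C\,d\pi$ is a contact form on $M$. Near $\partial M$ it is
$$\alpha=f(r)\,d\theta+h(r)\,d\phi,\qquad (f,h)=(2-r-C,\ Cp).$$
Extend it over $U$ in the same shape, with $(f,h)=(2-2r^2,r^2)$ near $r=0$ and with
\begin{equation}\label{eq:profile} fh'-hf'>0,\qquad pf'+h'<0,\qquad f'<0\qquad(0<r\le1).\end{equation}
To see that this is possible, join the two given pieces of the curve $(f,h)$ by a straight segment and round the corners. The first inequality says that $\alpha$ is a contact form. The second says that
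\begin{equation}\label{eq:pages} d\pi\wedge d\alpha>0\quad\text{on } Y-K'.\end{equation}
So $\xi=\ker\alpha$ is supported by the rational open book $(K',\pi)$. Note that $f(0)>0>f(1)$. This is where the sign in \eqref{eq:pi}, and hence the positivity of $p$, is used.

The next lemma is due to Hedden and Plamenevskaya \cite{HP}. We give the short deduction from the simplicity of $K'$.

\begin{lemma}\label{lem:tight} The contact structure $\xi$ is tight.
\end{lemma}

\begin{proof}
Hedden's theorem \cite{Hedden} states that if $S^3_p(K)$ is an L-space and $p\ge 2g$, then $\mathrm{rk}\,\HFKa(Y,K')=\mathrm{rk}\,\HFa(Y)$. It applies by \eqref{eq:large}, and the same equality then holds for $-Y$. Hence the homology of every level of the knot filtration injects into $\HFa(-Y)$. By \cite[Theorem 1]{HP}, the lowest nontrivial level has homology of rank one, and its generator maps to the contact invariant $c(\xi)$. Thus $c(\xi)\ne0$.
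\end{proof}

Draw $P$ as a framed link of unknots. Realize them as Legendrian unknots with Thurston--Bennequin number $-1$, and stabilize the $i$th one $b_i-2$ times. Each choice of signs for the stabilizations gives a Stein structure on $P$. Its first Chern class $\rho$ records the rotation numbers, so
\begin{equation}\label{eq:rot} |\rho(v_i)|\le b_i-2.\end{equation}
Let $\xi_\rho$ be the induced contact structure on $\partial P$.

\begin{theorem}\label{thm:class}
If $P$ is admissible, every tight contact structure on $\partial P$ is isotopic to some $\xi_\rho$.
\end{theorem}

This is due to Giroux \cite{Giroux} and Honda \cite{Honda} for chains, to Wu \cite{Wu} for stars with central weight at most $-3$, and to Ghiggini \cite{GhTight} for L-spaces with central weight $-2$. It follows that $(Y,\xi)$ has a Stein filling with underlying manifold $P$.

\subsection{Undoing the surgery symplectically}

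\begin{prop}\label{prop:cut}
Let $Z$ be any strong symplectic filling of $(Y,\xi)$. After rescaling its symplectic form, $Z$ embeds in a strong symplectic filling $X$ of a contact structure on $S^3$, with the following properties.
\begin{enumerate}
\item $X$ is obtained from $Z$ by attaching a two-handle along $K'$, and $X\cup B^4=Z\cup -W_p(K)$.
\item The cocore $\Delta$ of the handle is a symplectic disc, and its boundary is a transverse representative of $K$. Near $\partial X$, the Liouville field is tangent to $\Delta$.
\end{enumerate}
\end{prop}

\begin{proof}
After attaching a piece of the symplectization and rescaling, we may assume that the contact form on $\partial Z$ is $\alpha$. Attach the end $[0,\infty)\times Y$ with the form $\omega=d(e^s\alpha)$. On $[0,\infty)\times U$ put
$$x=e^sf(r),\qquad y=e^sh(r),\qquad\text{so that}\qquad \omega=dx\wedge d\theta+dy\wedge d\phi .$$
Rotation in $\theta$ is a free Hamiltonian circle action there, with moment map $x$. Fix $c>f(0)$. Since $f$ is decreasing and $f(1)<0$, the set $\{x\ge c\}$ is closed in the whole manifold and lies in $(0,\infty)\times \mathrm{int}\,U$. We may therefore make a symplectic cut \cite{Lerman}: delete $\{x>c\}$ and collapse the $\theta$-circles in $\{x=c\}$. The image of $\{x=c\}$ is a symplectic surface.

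The function $s$ is invariant, so it descends to the cut. Choose $S$ with $e^Sf(0)>c$. Let $X$ be the union of $Z$ with the part $s\le S$ of the cut, and let $\Delta\subset X$ be the image of $\{x=c,\ s\le S\}$. There is a unique $r_1\in(0,1)$ with $e^Sf(r_1)=c$, and $\Delta$ is the disc $r\le r_1$ with polar coordinates $(r,\phi)$. As $f'(r_1)\ne0$, the level $s=S$ is a smooth hypersurface transverse to $\Delta$. It is obtained from $Y-\{r<r_1\}$ by collapsing the curves of slope $\mu$ in the boundary. So it is $S^3$, and $\partial\Delta$ is $K$. The complement of a neighborhood of $\Delta$ in $X$ is $Z$ with a collar attached. This proves (1).

For convexity, consider the primitive
$$\alpha'=e^s\alpha+c\,d\pi$$
of $\omega$ on $[0,\infty)\times(Y-K')$. By \eqref{eq:pi}, over $U$ it is
$$\alpha'=(x-c)\,d\theta+(y+cp)\,d\phi .$$
The function $c-x$ is half the squared radius in the normal direction to $\Delta$, so $\alpha'$ is a smooth form on a neighborhood of $\partial X$. Its Liouville field over $U$ is $(x-c)\partial_x+(y+cp)\partial_y$. This is tangent to $\Delta$ and points outward along $\partial\Delta$. On the rest of $\partial X$ we have
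$$\alpha'\wedge d\alpha'=e^{2S}\alpha\wedge d\alpha+c\,e^S\,d\pi\wedge d\alpha>0$$
by \eqref{eq:pages}, so the field points outward there too.
\end{proof}

A fillable contact structure on $S^3$ is the standard one \cite{Eliashberg}, and its fillings are known.

\begin{theorem}[Gromov \cite{Gromov}, McDuff \cite{McDuff}]\label{thm:GM}
A strong symplectic filling $X$ of the standard $S^3$ contains disjoint symplectic spheres of square $-1$ whose blow-down is a four-ball, with completion symplectomorphic to the standard $\C^2$.
\end{theorem}

From now on $Z$ is diffeomorphic to $P$, so $b_2(X)=n+1$. Let $e_0,\dots,e_n$ be the classes of these spheres. They form a basis of $H_2(X)=H_2(X,\partial X)$, with $e_i\cdot e_j=-\delta_{ij}$ and $c_1(e_i)=1$. The class $[\Delta]$ generates $H_2(W_p(K))$, so we may number them so that $|[\Delta]\cdot e_i|=\sigma_i$.

\subsection{Holomorphic spheres}

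All almost complex structures below are tamed by the symplectic form. We use positivity of intersections, the adjunction inequality, Gromov compactness and generic transversality in their usual forms \cite{MS}. We also use three standard local facts about a $J$-holomorphic curve $\mathcal C$ in a four-manifold.

\begin{itemize}
\item[(C1)] The singularities of $\mathcal C$ are topologically equivalent to singularities of complex plane curves \cite{McDuffSing,MW}.
\item[(C2)] Let $E$ be an embedded $J$-holomorphic sphere of square $-1$, possibly a component of $\mathcal C$. After a small equisingular isotopy of $\mathcal C\cup E$, we can blow down $E$ symplectically so that the image of $\mathcal C$ is again holomorphic, with the singularity given by the complex blow-down. Nothing is changed outside a small neighborhood of $E$. If $\mathcal C$ is smooth and does not contain $E$, we may first perturb $E$ to meet $\mathcal C$ positively and transversely. The new singular point is then ordinary. See \cite[Sections 2 and 3]{GS}.
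\item[(C3)] Given a fibration by $J$-holomorphic spheres, none of them contained in $\mathcal C$, the projection of $\mathcal C$ to the base is an orientation-preserving branched cover. The local braid at a singular point or a tangency is conjugate to that of a complex curve germ of the same topological type \cite{BO,KK}.
\end{itemize}

We first put $X$ inside a closed manifold. Identify $\partial X$ with the unit sphere in $\C^2$, with coordinates $(z,w)$. By Bennequin's theorem \cite{Bennequin} we can choose the identification so that $K$ is a closed braid about $\{z=0\}$, on $N$ strands say. The maps of the sphere induced by $(z,w)\mapsto(z,tw)$, for $0<t\le 1$, keep a transverse closed braid transverse. So we may also assume that the cone on $K$ is an $N$-valued graph $w=u(z)$ with $|u|/|z|$ and $|du|$ as small as we like.

Attach the symplectization end to $X$, and extend $\Delta$ by the Liouville flow. Outside a compact set, the resulting pair is $\C^2$ together with the cone on $K$. Choose $R$ so large that this holds outside the region $|z|<R$, $|w|<R$. Make symplectic cuts along $|z|=4R$ and $|w|=4R$. We obtain a closed symplectic manifold $\overline X$ in which
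$$\Omega=\{|z|\ge R\}\cup\{|w|\ge 2R\}$$
is a subset of $S^2\times S^2$. It is covered by vertical spheres $\{z=\text{const}\}$ and horizontal spheres $\{w=\text{const}\}$, whose classes we call $V$ and $H$. From now on $\Delta$ denotes the extended disc, truncated at $|z|=2R$.

On $\Omega$ there is an almost complex structure $J_0$ for which all of these spheres, and also $\Delta\cap\Omega$, are holomorphic. Indeed, start with a product structure which is standard for $|z|,|w|\le 3R$, and near $\Delta$ replace it by
$$J_0(\zeta_1,\zeta_2)=(i\zeta_1,\ i\zeta_2+a\zeta_1).$$
Here $a$ is complex antilinear, equals $du\circ i-i\circ du$ along $\Delta$, and is supported near $\Delta$. Since $a$ is small, $J_0$ is tame. We only consider structures $J$ which agree with $J_0$ on $\Omega$.

Every closed $J$-curve has nonnegative intersection with $V$ and $H$. If both numbers vanish, it is disjoint from $\Omega$. So (C2), applied to such a sphere, leaves $\Omega$ and $J_0$ unchanged.

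\begin{lemma}\label{lem:exc}
For every such $J$ there is an embedded $J$-holomorphic sphere of square $-1$ in $\overline X-\Omega$. The same holds after blowing down such spheres, as long as the second Betti number exceeds two. If $J$ is generic among the structures making $\Delta$ holomorphic, then $e_0,\dots,e_n$ are represented by disjoint embedded $J$-holomorphic spheres.
\end{lemma}

\begin{proof}
The class $e_i$ has Gromov--Witten invariant one, so it is represented by a stable $J$-curve of genus zero. As $e_i\cdot V=e_i\cdot H=0$, every component is orthogonal to $V$ and $H$. Hence the components miss $\Omega$, and their classes lie in the negative definite lattice $H_2(X)$. Since $c_1(e_i)=1$, some component covers a simple curve $A$ with $c_1(A)\ge1$. Adjunction gives $-1\ge A^2\ge c_1(A)-2\ge -1$. So $A$ is an embedded sphere of square $-1$. After a blow-down the manifold is again obtained by capping a filling of $S^3$, so Theorem \ref{thm:GM} and the same argument apply.

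For the last claim, no component is contained in $\Delta\cup\Omega$, and $J$ can be perturbed freely outside this set. So for generic $J$ every nonconstant component has $c_1\ge1$. There is then only one, and it is simple and embedded. The spheres are disjoint because $e_i\cdot e_j=0$.
\end{proof}

Suppose that we have made $n+1$ successive blow-downs as in (C2), keeping $\Delta$ holomorphic. Let $\Delta_0$ be its image.

\begin{lemma}\label{lem:braid}
The knot $K$ is the closure of an $N$-strand braid which is a product of conjugates of positive half twists and of the local braids of the singular points of $\Delta_0$, one for each singular point.
\end{lemma}

\begin{proof}
The second homology of the blown-down manifold is spanned by $V$ and $H$, and every closed holomorphic curve is a nonnegative combination of them. So neither class can degenerate. By Gromov's argument \cite[2.4.A$_1$]{Gromov}, the spheres in these two classes form two transverse fibrations, and these identify the manifold with $S^2\times S^2$. The new coordinates can be chosen to agree with $z$ on $\{|z|\ge R\}$ and with $w$ on $\{|w|\ge 2R\}$.

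Over the circle $|z|=2R$, the new and old trivializations differ by a loop of diffeomorphisms of the disc $|w|\le 2R$ fixing its boundary. Such a loop is contractible. Hence $\partial\Delta_0$ is still our $N$-strand braid, up to conjugacy.

Now factor this braid over the finitely many critical values of the projection of $\Delta_0$ to the disc $|z|\le 2R$, and apply (C3). A tangency at a smooth point contributes a conjugate of a product of positive half twists.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lem:tight} and Theorem \ref{thm:class}, we may apply Proposition \ref{prop:cut} with $Z=P$. Theorem \ref{thm:GM} then shows that $P\cup -W_p(K)=X\cup B^4$ is diffeomorphic to $\#_{n+1}\CPb$. This is (1).

Choose a generic $J$ making $\Delta$ holomorphic, and let $E_0,\dots,E_n$ be the spheres given by Lemma \ref{lem:exc}. They miss $\partial\Delta$, which lies in $\Omega$. By positivity of intersections, $\Delta\cdot E_i=\sigma_i$. Perturb them to be transverse to $\Delta$ and blow them down. By (C2), the image $\Delta_0$ is an immersed symplectic disc with an ordinary $\sigma_i$-fold point in place of $E_i$, and with no other singularities. The end of the manifold and the conical end of the disc have not been touched. Undoing the compactification, we see $\Delta_0$ in a completed filling of $S^3$ with $b_2=0$, which is the standard $\C^2$. This is (2).

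Consider a complex germ with an ordinary $k$-fold point. After a small generic linear change of the projection, its branches are transverse to the fiber at the singular point, and all nearby tangencies are simple. So its local braid is a product of a conjugate of $\tau_k$ and conjugates of $\eta$. By Lemma \ref{lem:braid}, the knot $K$ is the closure of a product of conjugates of $\tau_{\sigma_0},\dots,\tau_{\sigma_n}$ and of $\eta$. We can put the factors in any order, at the cost of changing the conjugating braids. The half twists count the branch points of the projection of the normalization of $\Delta_0$. That is a degree $N$ branched cover of a disc by a disc, so there are $N-1$ of them. This is (3). \qed

\medskip
The braid in (3) is quasipositive, with exponent sum $\sum\sigma_i(\sigma_i-1)+N-1$. A knot which closes a quasipositive $N$-braid of exponent sum $e$ has $2g_4=e-N+1$, by Rudolph \cite{Rudolph}. Since $g=g_4(K)$, we recover Greene's formula
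\begin{equation}\label{eq:genus} 2g=\sum\sigma_i(\sigma_i-1),\qquad\text{that is,}\qquad \sum\sigma_i=p-2g.\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:twist}]
Delete the factors $a_i\tau_{\sigma_i}a_i^{-1}$ from the braid. They are pure braids, so the closure of what remains is a knot $K_*$. It is obtained from an unlink of $N$ components by attaching $N-1$ bands, and so it is a ribbon knot. Restoring the $i$th factor is a positive full twist along a disc $D_i$ which lies in a page of the braid axis and meets $K_*$ in $\sigma_i$ points. We may use a different page for each $i$.

The braid $\tau_k$ becomes trivial after $k(k-1)/2$ crossing changes. By \eqref{eq:genus}, the knot $K$ is turned into $K_*$ by $g$ crossing changes. Finally, the slicing number is at least the clasp number, which is at least $g_4(K)=g$.
\end{proof}

\section{A symplectic proof of the genus bound}\label{sec:genus}

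In this section we prove Theorem \ref{thm:genus}. The inequality comes from computing the Chern class of $\xi$. In the case of equality we replace the Stein filling by one in which the spheres $v_i$ are symplectic. The singularities of $\Delta_0$ then merge into a single cusp.

\subsection{The canonical contact structure}

\begin{lemma}\label{lem:max}
If $\rho$ satisfies \eqref{eq:rot}, then $\rho^2\ge\kappa^2$, with equality only for $\rho=\pm\kappa$.
\end{lemma}

\begin{proof}
Let $Q$ be the intersection matrix of $P$. It is negative definite, its off-diagonal entries are nonnegative, and its graph is connected. Hence all entries $m_{ij}$ of $-Q^{-1}$ are positive, and
$$-\rho^2=\sum m_{ij}\,\rho(v_i)\rho(v_j)\ \le\ \sum m_{ij}(b_i-2)(b_j-2)=-\kappa^2.$$
Equality forces $\rho(v_i)\rho(v_j)=(b_i-2)(b_j-2)$ for all $i$ and $j$.
\end{proof}

\begin{lemma}\label{lem:can}
Each of $\xi_\kappa$ and $\xi_{-\kappa}$ has a strong filling, diffeomorphic to $P$, in which the spheres of the plumbing are symplectic and meet positively and orthogonally.
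\end{lemma}

\begin{proof}
By Gay and Stipsicz \cite{GaySt}, a negative definite configuration of symplectic surfaces meeting orthogonally has a convex neighborhood. This gives a form $\omega$ on $P$ with $c_1=-\kappa$. Its boundary is tight, so it is some $\xi_\rho$. Comparing the three-dimensional invariants $\frac14(c_1^2-3\,\mathrm{sign}-2\chi)$ of the plane field gives $\rho^2=\kappa^2$. So $\rho=\pm\kappa$.

Replacing $\omega$ by $-\omega$, and reversing the orientations of all the spheres, gives a filling of the same kind for $\xi_\rho$ with its coorientation reversed. That contact structure bounds the conjugate Stein structure, which has $c_1=-\rho$. Stein structures on $P$ with isotopic boundaries have the same Chern class, by Lisca and Mati\'c \cite{LM}. By Theorem \ref{thm:class}, the reversed structure is therefore $\xi_{-\rho}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:genus}}

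We have $p\ge 2g$ by \eqref{eq:large}. Write $\xi=\xi_\rho$, and let $X$ be built from the corresponding Stein filling. Since $c_1(e_i)=1$, we have $c_1(X)^2=-(n+1)$. There is an orthogonal splitting
$$H_2(X;\Q)=H_2(P;\Q)\oplus\Q\,[\Delta],\qquad [\Delta]=-\sum\sigma_ie_i .$$
The class $c_1(X)$ restricts to $\rho$ on the first summand. On the second, $[\Delta]^2=-p$, and $c_1([\Delta])=-(p-2g)$ by \eqref{eq:genus}. Therefore
\begin{equation}\label{eq:square} (p-2g)^2=p\,(n+1+\rho^2).\end{equation}
The inequality now follows from Lemma \ref{lem:max}.

Suppose that equality holds, so that $\rho=\pm\kappa$. Apply Proposition \ref{prop:cut} again, this time to the filling $Z$ of Lemma \ref{lem:can}, and form $\overline X$ as before. The disc $\Delta$ is disjoint from the $v_i$, so we can choose $J$ making
$$\mathcal C=\Delta\cup v_1\cup\dots\cup v_n$$
holomorphic. Use Lemma \ref{lem:exc} and (C2) to blow down $n+1$ times, keeping the image of $\mathcal C$ holomorphic at every stage. Let $E\subset\overline X$ be the first sphere which is blown down.

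\begin{lemma}\label{lem:cusp}
The image $\Delta_0$ of $\Delta$ has at most one singular point, and it has a single branch there.
\end{lemma}

\begin{proof}
At the end of the process no closed holomorphic curve is disjoint from $\Omega$. So each $v_i$ is contracted at some stage, and this accounts for $n$ of the $n+1$ steps. The first step is not one of them, because $v_i^2\le-2$. Thus the curves which get contracted are exactly $E,v_1,\dots,v_n$. Each step divides the second homology by the class of the sphere contracted, so these curves generate $H_2(X)$.

As $H_1(P)=0$, the knot $K'$ bounds a surface in $P$. Together with the core of the two-handle, this gives a class in $H_2(X)$ which meets the cocore $\Delta$ once. Since $\Delta\cdot v_i=0$ for all $i$, it follows that $\Delta\cdot E=\pm1$. By positivity of intersections, $\Delta$ meets $E$ in a single point, and it misses the $v_i$. So $\Delta$ maps injectively onto $\Delta_0$, and the map is an embedding away from that point.
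\end{proof}

Let $K_0$ be the link of $\Delta_0$ at the image of this point. By (C1), it is an algebraic knot. The local braid $\beta_0$ there has some number $m\le N$ of strands, and its closure is $K_0$. By Lemma \ref{lem:braid}, after reordering and conjugating, $K$ is the closure of
$$\beta_0\ \prod_{j}c_j\,\eta\,c_j^{-1}\ \in B_N .$$
The total branching of the disc $\Delta_0$ over the base is $N-1$, and our point contributes $m-1$. So there are $N-m$ half twists.

The closure of $\beta_0$ in $B_N$ is the split union of $K_0$ with an unlink of $N-m$ components. The knot $K$ is obtained from it by attaching $N-m$ bands. This is a ribbon concordance $K\ge K_0$. Both knots are fibered, and
$$g(K_0)=g_4(K_0)=g_4(K)=g(K),$$
so their Alexander polynomials have the same degree. Gordon \cite[Lemma 3.4]{Gordon} proves that if $K\ge K_0$, if the commutator subgroup of the group of $K$ is transfinitely nilpotent, and if the Alexander polynomials have the same degree, then $K=K_0$. The commutator subgroup of a fibered knot is free, so this applies. Hence $K$ is algebraic. \qed

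\begin{proof}[Proof of Corollary \ref{cor:torus}]
Take the minimal embedded resolution of the curve $z^a=w^b$ in $B^4$. Then blow up $p-ab$ more times, each time at the point where the proper transform meets the exceptional set. The multiplicities $m_i$ of the curve at all the centers satisfy
$$\sum m_i^2=p,\qquad \sum m_i(m_i-1)=2g(T_{a,b}).$$
The exceptional curves other than the last one have squares at most $-2$, and they form a chain or a star with three legs. Their neighborhood $P$ is the complement of a neighborhood of the proper transform. So $\partial P=S^3_p(T_{a,b})$, which is an L-space, and $P$ is admissible.

The canonical class of the blown-up ball restricts to $\kappa$ on $P$. The computation which gave \eqref{eq:square} now shows that
$$\bigl(p-2g(T_{a,b})\bigr)^2=p\,(n+1+\kappa^2).$$
The corollary follows by applying Theorem \ref{thm:genus} to $K$.
\end{proof}

\section{What remains of the Berge conjecture}\label{sec:rest}

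Theorem \ref{thm:genus} implies that $\rho\ne\pm\kappa$ whenever $K$ is hyperbolic. Consider the $(-2,3,7)$ pretzel knot, with $g=5$ and $p=18$. Here $(b_1,b_2,b_3)=(4,3,2)$ and $\sigma=(1,2,2,3)$. Equation \eqref{eq:square} gives $\rho^2=-4/9$, whereas $\kappa^2=-2$. The only Chern classes with this square take the values $(0,\pm1,0)$ on the $v_i$. Thus $v_1$ has square $-4$ and Chern number zero, and by adjunction neither of its orientations is represented by a symplectic sphere.

For such a surgery Theorem \ref{thm:main} still produces the rational curve, but the count in Lemma \ref{lem:cusp} fails. At least two of the contracted spheres lie outside the plumbing, and they meet $\Delta$ in several points. The braid then presents $K$ by attaching bands to a link, and Gordon's theorem no longer applies. To prove the Berge conjecture along these lines, one would have to control those bands. We do not know how to do so.

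\begin{thebibliography}{99}

\bibitem{Baker} K.~L. Baker, \emph{Small genus knots in lens spaces have small bridge number}, Algebr. Geom. Topol. 6 (2006).

\bibitem{BEV} K.~L. Baker, J.~B. Etnyre and J.~Van Horn-Morris, \emph{Cabling, contact structures and mapping class monoids}, J. Differential Geom. 90 (2012).

\bibitem{Bennequin} D.~Bennequin, \emph{Entrelacements et \'equations de Pfaff}, Ast\'erisque 107--108 (1983).

\bibitem{Berge} J.~Berge, \emph{Some knots with surgeries yielding lens spaces}, arXiv:1802.09722.

\bibitem{BO} M.~Boileau and S.~Orevkov, \emph{Quasi-positivit\'e d'une courbe analytique dans une boule pseudo-convexe}, C. R. Acad. Sci. Paris S\'er. I 332 (2001).

\bibitem{dJvS} T.~de Jong and D.~van Straten, \emph{Deformation theory of sandwiched singularities}, Duke Math. J. 95 (1998).

\bibitem{Eliashberg} Y.~Eliashberg, \emph{Contact 3-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier 42 (1992).

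\bibitem{Gay} D.~T. Gay, \emph{Symplectic 2-handles and transverse links}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{GaySt} D.~T. Gay and A.~I. Stipsicz, \emph{Symplectic surgeries and normal surface singularities}, Algebr. Geom. Topol. 9 (2009).

\bibitem{GhFib} P.~Ghiggini, \emph{Knot Floer homology detects genus-one fibred knots}, Amer. J. Math. 130 (2008).

\bibitem{GhTight} P.~Ghiggini, \emph{On tight contact structures with negative maximal twisting number on small Seifert manifolds}, Algebr. Geom. Topol. 8 (2008).

\bibitem{Giroux} E.~Giroux, \emph{Structures de contact en dimension trois et bifurcations des feuilletages de surfaces}, Invent. Math. 141 (2000).

\bibitem{GS} M.~Golla and L.~Starkston, \emph{The symplectic isotopy problem for rational cuspidal curves}, Compos. Math. 158 (2022).

\bibitem{Gordon} C.~McA. Gordon, \emph{Ribbon concordance of knots in the 3-sphere}, Math. Ann. 257 (1981).

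\bibitem{GreeneLens} J.~E. Greene, \emph{The lens space realization problem}, Ann. of Math. 177 (2013).

\bibitem{GreeneCable} J.~E. Greene, \emph{L-space surgeries, genus bounds, and the cabling conjecture}, J. Differential Geom. 100 (2015).

\bibitem{Gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{Hedden} M.~Hedden, \emph{On Floer homology and the Berge conjecture on knots admitting lens space surgeries}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem{HP} M.~Hedden and O.~Plamenevskaya, \emph{Dehn surgery, rational open books and knot Floer homology}, Algebr. Geom. Topol. 13 (2013).

\bibitem{Honda} K.~Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).

\bibitem{KK} V.~M. Kharlamov and Vik.~S. Kulikov, \emph{On braid monodromy factorizations}, Izv. Math. 67 (2003).

\bibitem{Lerman} E.~Lerman, \emph{Symplectic cuts}, Math. Res. Lett. 2 (1995).

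\bibitem{LMP} T.~Li, Y.~Moriah and T.~Pinsky, \emph{Tunnel number one knots satisfy the Berge conjecture}, Geom. Topol. 29 (2025).

\bibitem{LM} P.~Lisca and G.~Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997).

\bibitem{McDuff} D.~McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).

\bibitem{McDuffSing} D.~McDuff, \emph{Singularities of $J$-holomorphic curves in almost complex 4-manifolds}, J. Geom. Anal. 2 (1992).

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{MW} M.~Micallef and B.~White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. 141 (1995).

\bibitem{Ni} Y.~Ni, \emph{Knot Floer homology detects fibred knots}, Invent. Math. 170 (2007).

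\bibitem{FourBall} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and the four-ball genus}, Geom. Topol. 7 (2003).

\bibitem{Lens} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology 44 (2005).

\bibitem{Ras} J.~Rasmussen, \emph{Lens space surgeries and L-space homology spheres}, arXiv:0710.2531.

\bibitem{Rudolph} L.~Rudolph, \emph{Quasipositivity as an obstruction to sliceness}, Bull. Amer. Math. Soc. 29 (1993).

\bibitem{SS} M.~Schmalian and S.~Sivek, \emph{Lens space surgeries on knots of small genus}, arXiv:2609.39260.

\bibitem{Wu} H.~Wu, \emph{Legendrian vertical circles in small Seifert spaces}, Commun. Contemp. Math. 8 (2006).

\bibitem{Yamada} Y.~Yamada, \emph{Lens space surgeries as A'Campo's divide knots}, Algebr. Geom. Topol. 9 (2009).

\end{thebibliography}

\end{document}
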